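\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\sA}{\mathcal A}
\newcommand{\sL}{\mathcal L}

\title{Entire curves on compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32J27, 32Q45, 32J18, 14E30, 32W20}
\keywords{Rational curves, entire curves, adjoint classes, holomorphic discs, Kobayashi's conjecture}

\begin{document}

\begin{abstract}
By theorems of Cao--H\"oring and Ou, a compact K\"ahler manifold whose canonical bundle is not nef contains a rational curve. We give a generalisation that holds on every compact complex manifold $X$: if $\eta$ is a closed semipositive $(1,1)$-form and $K_X+\eta$ is not nef, or is nef of volume zero, then $X$ contains an entire curve of $\eta$-area at most $\dim X+1$. For a K\"ahler form $\eta$ this yields $K_X$-negative rational curves with the optimal bound. For $\eta=0$ it yields Kobayashi's conjecture with no K\"ahler assumption: a compact hyperbolic manifold is projective and its canonical bundle is ample. The main tool is a maximum principle on the space of holomorphic discs.
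\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

On a projective manifold, the failure of $K_X$ to be nef is always witnessed by a rational curve \cite{Mor82}. Cao and H\"oring extended this to compact K\"ahler manifolds with pseudoeffective canonical bundle, assuming that uniruledness is characterised by the non-pseudoeffectivity of the canonical bundle in lower dimension. That characterisation was then proved by Ou.

\begin{theorem}[{\cite[Thm.1.3]{CH20}, \cite[Thm.1.1]{Ou25}}]\label{thmCH}
A compact K\"ahler manifold $X$ with $K_X$ pseudoeffective and not nef contains a $K_X$-negative rational curve.
\end{theorem}

The K\"ahler picture has since been completed by a cone theorem \cite{HP24} and a base point free theorem \cite{HX26}. Li, Sun, Wang and Zhou \cite{LSWZ26} found a proof by holomorphic discs, which also gives the Miyaoka--Mori theorem \cite{MM86} with the optimal constant $\dim X+1$ of \cite{JLR25}. All these results concern K\"ahler spaces or their bimeromorphic models. Our aim is to remove the K\"ahler hypothesis. The conclusion has to be reformulated for this purpose:

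\begin{example}
Let $Y$ be the blow-up of an abelian surface in a point, with exceptional curve $E$. Remove the zero section from $\mathcal O_Y(E)$ and divide by the multiplication by $2$. We obtain an elliptic bundle $p:X\to Y$ such that $S=p^{-1}(E)$ is a Hopf surface and $K_X=p^*K_Y=\mathcal O_X(S)$. The restriction $K_X|_S$ is the dual of a non-zero effective divisor, so $K_X$ is pseudoeffective and not nef. A rational curve would lie in $S$ or in a fibre of $p$, so there is none.
\end{example}

An \emph{entire curve} is a non-constant holomorphic map $\C\to X$. Rational curves are exactly the entire curves of finite area, and it is in this form that the theorem survives.

\begin{theorem}\label{thmmain}
Let $X$ be a compact complex manifold of dimension $n\geq1$, and let $\eta$ be a smooth closed semipositive $(1,1)$-form on $X$. Suppose that
\begin{equation}\tag{H}\label{H}
\int_\C f^*\eta>n+1\qquad\text{for every entire curve }f:\C\to X.
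\end{equation}
Then the following holds:
\begin{enumerate}
\item[\rm(a)] The class $K_X+\eta$ is nef and $(K_X+\eta)^n>0$.
\item[\rm(b)] If the de Rham class of $\eta$ is rational, or if $X$ is in Fujiki's class $\mathcal C$, then $K_X+\eta$ is a K\"ahler class. In the first case $X$ is projective.
\end{enumerate}
\end{theorem}

The integral in \eqref{H} may be infinite. The constant is optimal: take for $\eta$ the Fubini--Study form in $c_1(\PP^n)$. Applying (a) to K\"ahler forms we get back Theorem \ref{thmCH}, together with the bound of \cite{LSWZ26}.

\begin{corollary}\label{corkaehler}
Let $X$ be a compact K\"ahler manifold of dimension $n$ with $K_X$ not nef. Then $X$ contains a rational curve $\Gamma$ with $0<-K_X\cdot\Gamma\leq n+1$.
\end{corollary}

The opposite extreme is $\eta=0$.

\begin{corollary}\label{corkobayashi}
A compact complex manifold without entire curves is projective and has ample canonical bundle.
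\end{corollary}

This is Kobayashi's conjecture \cite{Kob70}. For K\"ahler manifolds it is a theorem of \cite{OAI26}, with another proof in \cite{LSWZ26}. Here the existence of a K\"ahler metric is part of the conclusion. In particular the theorem of Wu and Yau \cite{WY16} on negative holomorphic sectional curvature holds for Hermitian metrics. Between the two extremes we have:

\begin{corollary}\label{corfibration}
Let $\pi:X\to Y$ be a holomorphic map from a compact complex manifold to a compact K\"ahler manifold. If no fibre of $\pi$ contains an entire curve, then $X$ is K\"ahler. Thus if $K_X$ is not nef, then $X$ contains a $K_X$-negative rational curve or an entire curve contracted by $\pi$.
\end{corollary}

One would like to have (b) for every $X$ and $\eta$, and we do not prove this. By (a) it would follow from the conjecture of Demailly and P\u aun \cite{DP04} that a compact complex manifold carrying a nef class of positive volume is in the class $\mathcal C$. The three corollaries do not depend on that conjecture.

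\subsection{The strategy}

To a $(1,1)$-form $\rho$ and a holomorphic disc $f:\D\to X$ one associates the characteristic
$$
T_\rho(f)=\int_\D\log\frac1{|z|^2}\,f^*\rho .
$$
If $\rho$ is closed and $T_\rho$ is bounded below, then the class of $\rho$ is nef. Let $\kappa$ be a curvature form of $K_X$, and let $e^{-s(f)/2}$ be, roughly, the radius at which $f$ leaves a coordinate ball around $f(0)$. Hypothesis \eqref{H} and Brody's lemma give
$$
T_\eta(f)\geq a\,s(f)-C\qquad\text{for some }a>n+1 .
$$
On the other hand, a holomorphic frame of $f^*T_X$ that is unitary on $\partial\D$ has squared determinant $e^{-T_\kappa(f)}$ at the origin. So if $T_\kappa(f)$ is very negative, we can move the disc a lot near its centre while hardly moving its boundary. This is impossible for a disc that maximises a suitable functional, and for such a disc we obtain
$$
-T_\kappa(f)\leq(n+1)\,s(f)+\text{a small error}.
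$$
The two inequalities show that $K_X+\eta$ is nef. We then repeat the argument with frames that are unitary for the solution of a Monge--Amp\`ere equation of the type used in \cite{WY16}. This bounds the volume from below.

\subsection{A maximum principle for discs}

The variational framework comes from \cite{LSWZ26}. We take from that paper the use of $T_\rho$, the second variation along boundary-unitary frames (which go back to \cite{WM57,BR03}), and the Green energy as a means of preventing bubbling.

In \cite{LSWZ26} extremal discs are produced by adding the K\"ahler area to the functional. Its second variation is a boundary term because the metric is closed. For a Hermitian metric there is also an interior term, and the frames can be exponentially large in the interior. Our main technical result, Theorem \ref{thmmax}, avoids this term. We penalise the derivative of the disc only on a very thin collar along $\partial\D$, and we multiply the frames by a holomorphic function that makes them bounded on this collar. The point is that \eqref{H} bounds the area of the disc by a constant times the inverse width of the collar. This is exactly what is needed for the multiplication to cost only a bounded factor at the origin.

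\section{Notation and terminology}

Manifolds are connected. We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $dA$ is the Lebesgue measure on $\C$. For $\rho=\frac i{2\pi}\sum\rho_{j\bar k}\,dz_j\wedge d\bar z_k$ we write $\rho(v)=\sum\rho_{j\bar k}v_j\bar v_k$, so $f^*\rho=\rho(f')\,dA/\pi$. For a Hermitian metric $g$ we set $|v|_g^2=g(v)$. The form $\kappa_g=dd^c\log\det(g_{j\bar k})$ represents $K_X$.

We fix a Hermitian metric $\omega$ on $X$ and set $\kappa=\kappa_\omega$, $|v|=|v|_\omega$. Classes are taken in Bott--Chern cohomology. A class is \emph{nef} if for every $t>0$ it contains a smooth form $\geq-t\omega$.

We write $\oint$ for the mean value over $\partial\D$, and $H[v]$ for the harmonic extension of $v|_{\partial\D}$. The Green function of $\D$ is
\begin{equation}\label{green}
G(z,z')=\log\Big(1+\frac{(1-|z|^2)(1-|z'|^2)}{|z-z'|^2}\Big).
\end{equation}
If $v$ is continuous on $\overline\D$ and $v_{z\bar z}\in L^2(\D)$, then
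\begin{equation}\label{riesz}
\int_\D G(z,\cdot)\,dd^cv=H[v](z)-v(z).
\end{equation}

\begin{definition}
We denote by $\sA$ the set of holomorphic maps $f:\D\to X$ with $|f'|\in L^4(\D)$. They are continuous on $\overline\D$. We set $\sA_x=\{f\in\sA\mid f(0)=x\}$. A sequence in $\sA$ \emph{converges weakly} if it converges uniformly on $\overline\D$ and its derivatives are bounded in $L^4$.
\end{definition}

By \cite[Thm.1.1]{For07} the set $\sA$ is a complex Banach manifold, and its tangent space at $f$ consists of the holomorphic sections of $f^*T_X$ of class $W^{1,4}$. The evaluation at $0$ is a submersion, so $\sA_x$ is a submanifold whose tangent vectors are the sections vanishing at $0$. Let $\xi$ be a tangent vector at $f$, and let $(f_t)$ be a holomorphic family with $f_0=f$ and derivative $\xi$. For a function $\Phi$ of class $C^2$ we set
$$
\partial\Phi(\xi)=\partial_t\Phi(f_t)|_{t=0},\qquad
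\sL\Phi(\xi)=\partial_t\partial_{\bar t}\Phi(f_t)|_{t=0}.
$$

Let $\rho$ be a smooth real $(1,1)$-form. The map $f\mapsto\rho(f')$ from $\sA$ to $L^2(\D)$ is smooth, and it sends weakly convergent sequences to weakly convergent sequences. Thus $T_\rho$ is smooth and weakly continuous. If $\rho$ is closed, the coefficients of its pull-back by $(t,z)\mapsto f_t(z)$ satisfy
\begin{equation}\label{closed}
\partial_t\rho_{z\bar z}=\partial_z\rho_{t\bar z},\qquad
\partial_t\partial_{\bar t}\rho_{z\bar z}=\partial_z\partial_{\bar z}\rho_{t\bar t}.
\end{equation}
By \eqref{riesz} we obtain, for $\rho$ closed and $\xi(0)=0$,
\begin{equation}\label{leviT}
\sL T_\rho(\xi)=\oint\rho(\xi).
\end{equation}

We will use the following form of the Poletsky--Rosay theorem.

\begin{theorem}[{\cite[Thm.1.2]{LSWZ26}, cf. \cite{Mag11}}]\label{thmenvelope}
Let $\rho$ be a smooth closed real $(1,1)$-form on a complex manifold. Let $\psi(x)$ be the infimum of $T_\rho(f)$ over the discs $f$ that are holomorphic near $\overline\D$ and satisfy $f(0)=x$. Then $\psi$ is $\rho$-plurisubharmonic or identically $-\infty$.
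\end{theorem}

\noindent\textbf{Convention.} In Sections \ref{secgreen} to \ref{secpos} we assume \eqref{H}. The letters $C$ and $c$ denote positive constants, varying from line to line, that depend only on $(X,\omega,\eta)$. A constant $C_g$ may also depend on a Hermitian metric $g$.

\section{The Green energy of a disc}\label{secgreen}

Hypothesis \eqref{H} enters the estimates only through the following lemma.

\begin{lemma}\label{lembrody}
There exist $a>n+1$ and $R>0$ such that $|f'(0)|\leq R$ for every holomorphic map $f:\D\to X$ with $\int_\D f^*\eta\leq a$.
\end{lemma}

\begin{proof}
Otherwise there are discs $f_j$ of $\eta$-area at most $n+1+1/j$ with $|f_j'(0)|\to\infty$. By Brody's lemma \cite{Bro78}, injective reparametrisations of a subsequence converge locally uniformly to an entire curve. Since $\eta\geq0$, its $\eta$-area is at most $n+1$.
\end{proof}

For $f\in\sA$ consider the positive measure $\mu=f^*\eta$, and set
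$$
I(f)=\iint G\,d\mu\,d\mu,\qquad
r(z)=\max\Big\{\varrho\leq\tfrac14(1-|z|)\ \Big|\ \mu(D(z,\varrho))\leq a\Big\}.
$$
Since $G\in L^2(\D\times\D)$, the function $I$ is smooth on $\sA$.

\begin{lemma}\label{lemradius}
Let $f\in\sA$. Then
\begin{enumerate}
\item[\rm(a)] $|f'|\leq R/r$;
\item[\rm(b)] $\int_{|z|<1-t}r^{-2}\,dA\leq C(t^{-1}+I(f))$ for $0<t<1$;
\item[\rm(c)] $2\pi\log(1+t/r(z_0))\leq2\pi+\int_{D(z_0,t)}r^{-2}\,dA$ whenever $D(z_0,t)\subset\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (a) is Lemma \ref{lembrody} applied on $D(z,r(z))$. The function $r$ is $1$-Lipschitz, so $r(z)\leq r(z_0)+|z-z_0|$, and (c) follows by integration.

For (b) set $d(z)=1-|z|$ and $Z=\{r\leq d/8\}$. The complement of $Z$ contributes at most $C/t$. For $z\in Z$ we have $\mu(D(z,\varrho))\geq a>1$ when $r(z)\leq\varrho\leq2r(z)$, hence
$$
r(z)^{-2}\leq3\int_0^{d(z)/4}\mu(D(z,\varrho))^2\,\frac{d\varrho}{\varrho^3}.
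$$
If $z_1,z_2\in D(z,\varrho)$ and $\varrho\leq d(z)/4$, then $z\in D(z_1,\varrho)$ and
$\frac12|z_1-z_2|\leq\varrho\leq\frac13\min_i d(z_i)$. Thus Fubini's theorem and \eqref{green} give
$$
\int_Zr^{-2}\,dA\leq3\pi\iint\log^+\frac{\min_i d(z_i)}{|z_1-z_2|}\,d\mu(z_1)\,d\mu(z_2)\leq3\pi I(f).\qedhere
$$
\end{proof}

Although $I$ controls the interior of the disc, its Levi form is bounded above in terms of boundary values.

\begin{lemma}\label{lemleviI}
For every tangent vector $\xi$ at $f\in\sA$ we have
$$
\sL I(\xi)\leq2\,\sup_{\partial\D}\eta(\xi)\int_\D f^*\eta .
$$
\end{lemma}

\begin{proof}
In the notation of \eqref{closed} set $v=\eta_{t\bar t}=\eta(\xi)$ and $b=\eta_{t\bar z}$ at $t=0$. Let $y\in W^{1,2}_0(\D)$ be the solution of $y_{z\bar z}=-b_z$. Differentiating the quadratic form $I$ and using \eqref{closed} and \eqref{riesz}, we get
$$
\sL I(\xi)=2\int(H[v]-v)\,d\mu+\frac2\pi\int b_z\,\bar y\,dA.
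$$
Integration by parts shows that $\int b_z\bar y\,dA$ is equal to $\|y_{\bar z}\|_{L^2}^2$ and also to $-\int b\,\overline{y_{\bar z}}\,dA$. Hence it is at most $\|b\|^2_{L^2}$. Since $\eta$ is semipositive we have $|b|^2\leq v\,\eta(f')$. So the last term is at most $2\int v\,d\mu$, and $\sL I(\xi)\leq2\int H[v]\,d\mu$.
\end{proof}

\section{The maximum principle}

Given holomorphic sections $v_1,\dots,v_n$ of $f^*T_X$ of class $W^{1,4}$, we call \emph{test fields} the sections
$$
\xi=\sum_{j=1}^n(c_jz+c_j'z^2)\,v_j,\qquad c_j,c_j'\in\C,\quad\sum_j(|c_j|^2+|c_j'|^2)\leq1 .
$$
The set of test fields is invariant under a constant unitary change of $(v_j)$.

\begin{theorem}\label{thmmax}
There is a constant $C_1$, depending only on $(X,\omega,\eta)$, with the following property. Let $g$ be a Hermitian metric on $X$, let $x\in X$, and let $\Phi:\sA_x\to\R$ be of class $C^2$, weakly continuous and bounded above. Then there exist a disc $f\in\sA_x$ with $\Phi(f)\geq\sup\Phi-1$ and holomorphic $W^{1,4}$ sections $v_1,\dots,v_n$ of $f^*T_X$ such that
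\begin{enumerate}
\item[\rm(a)] $\log|v_1(0)\wedge\dots\wedge v_n(0)|_g^2\geq-T_{\kappa_g}(f)-C_1$;
\item[\rm(b)] $\oint|\xi|_g^2\leq C_1$ for every test field $\xi$;
\item[\rm(c)] $\sL\Phi(\xi)\leq1$ for every test field $\xi$.
\end{enumerate}
\end{theorem}

It will be essential that $C_1$ does not depend on $g$.

Let $L\geq100$ be an integer and $\delta=2\pi/L$. We use the coordinate $w=u+i\theta$ defined by $z=e^{-\delta w}$, so that $\theta\in\R/L\Z$ and $\D\setminus\{0\}=\{u>0\}$. Define smooth functions on $\sA$ by
$$
P_L(f)=\frac1L\int_{0<u<1}|\partial_wf|^4\,du\,d\theta,\qquad E_L=P_L+\frac IL .
$$
For a fixed disc $f$ we have $E_L(f)\to0$ as $L\to\infty$. The constants below are independent of $L$.

\begin{lemma}\label{lemframes}
Let $g$ be a Hermitian metric, and let $f\in\sA$ satisfy $E_L(f)\leq1$. Then there are holomorphic $W^{1,4}$ sections $v_1,\dots,v_n$ of $f^*T_X$ that satisfy {\rm(a)} and {\rm(b)} of Theorem \ref{thmmax}, and such that $\sL E_L(\xi)\leq C_g$ for every test field $\xi$.
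\end{lemma}

Let us first see how the lemma implies the theorem.

\begin{proof}[Proof of Theorem \ref{thmmax}]
Set $\beta=\min(1,1/C_g)$, with $C_g$ as in Lemma \ref{lemframes}. Choose $f_0\in\sA_x$ with $\Phi(f_0)\geq\sup\Phi-\beta/2$, and then $L$ with $E_L(f_0)\leq1/2$.

Along a maximising sequence for $\Phi-\beta E_L$, both $P_L$ and $I$ are bounded. By Lemma \ref{lemradius} the derivatives are uniformly bounded on $\{|z|\leq e^{-\delta}\}$, and $P_L$ bounds them in $L^4$ on the rest of $\D$. By the Sobolev embedding a subsequence converges weakly to some $f\in\sA_x$. The function $E_L$ is weakly lower semicontinuous by Fatou's lemma, so $f$ is a maximum point of $\Phi-\beta E_L$.

We have $\Phi(f)-\beta E_L(f)\geq\sup\Phi-\beta$. Hence $\Phi(f)\geq\sup\Phi-1$ and $E_L(f)\leq1$. For the sections given by Lemma \ref{lemframes}, the maximality of $f$ yields $\sL\Phi(\xi)\leq\beta\,\sL E_L(\xi)\leq1$.
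\end{proof}

\begin{proof}[Proof of Lemma \ref{lemframes}]
Set $z^*=1/\bar z$ and extend $f$ to $\{|z|>1\}$ by $f(z)=f(z^*)$. For $k\in\Z/L\Z$ let $Q_k(t)$ be the square $\{|u|<t,\ |\theta-k|<t\}$. Derivatives and norms on these squares refer to the coordinate $w$.

\medskip
{\em Step 1. Size of the disc.}
Set $D_k=1+\|df\|_{L^4(Q_k(2))}$. We claim that
\begin{equation}\label{size}
\int_\D f^*\omega\leq CL,\qquad\sum_k\log D_k\leq CL .
\end{equation}
Since $I(f)\leq L$, Lemma \ref{lemradius}(b) gives
\begin{equation}\label{rL}
\int_{u>1/2}r^{-2}\,dA\leq CL .
\end{equation}
By Lemma \ref{lemradius}(a) this bounds the area of $f$ on $\{u\geq1\}$. The area on $\{0<u<1\}$ is at most $CL$ because $P_L(f)\leq1$.

Let $z_k$ be a minimum point of $r$ on $\{1\leq u\leq2,\ |\theta-k|\leq2\}$. On this rectangle $|\partial_wf|\leq R\delta/r(z_k)$, so
$$
\log D_k\leq C+\log\Big(1+\frac{\delta}{4r(z_k)}\Big)+\int_{0<u<1,\ |\theta-k|<2}|\partial_wf|^4\,du\,d\theta .
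$$
The discs $D(z_k,\delta/4)$ lie in $\{u>1/2\}$ and have bounded overlap. We sum over $k$ and use Lemma \ref{lemradius}(c), \eqref{rL} and $P_L(f)\leq1$. This proves \eqref{size}.

\medskip
{\em Step 2. A unitary frame and its reflection.}
The bundle $f^*T_X$ has a frame that is holomorphic on $\D$ and continuous on $\overline\D$ \cite{Lei76}. Its Gram matrix for $g$ is continuous and positive definite on $\partial\D$. By the Wiener--Masani theorem \cite{WM57} it is almost everywhere equal to $A^*A$, where $A$ and $A^{-1}$ are bounded holomorphic matrices on $\D$. We thus obtain a bounded holomorphic frame $e_1,\dots,e_n$, with bounded dual frame $(e_j^\vee)$, whose radial limits are $g$-unitary almost everywhere.

For $|z|>1$ define $e_j(z)\in T_{X,f(z)}$ by $\langle\,\cdot\,,e_j(z)\rangle_g=e_j^\vee(z^*)$. Fix a smooth $\C$-linear embedding $T_X\subset X\times\C^N$, and view $e_j$ as a function with values in $\C^N$. On either side of $\partial\D$ it is locally the product of a smooth matrix function of $f$ and a holomorphic vector. Therefore
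\begin{equation}\label{dbar}
|\bar\partial e_j|\leq C_g\,|df|\,|e_j| .
\end{equation}
The function $e_j$ is bounded and its radial limits from the two sides agree almost everywhere. So the distribution $\bar\partial e_j$ has no part supported on $\partial\D$, and it lies in $L^4_{\rm loc}$. By elliptic regularity $e_j\in W^{1,4}_{\rm loc}$, in particular $e_j$ is continuous.

The function $\log|e_1\wedge\dots\wedge e_n|_g^2$ vanishes on $\partial\D$, and its $dd^c$ on $\D$ is $f^*\kappa_g$. By \eqref{riesz},
\begin{equation}\label{det}
\log|e_1(0)\wedge\dots\wedge e_n(0)|_g^2=-T_{\kappa_g}(f).
\end{equation}
Let $\nu$ be the measure $f^*\omega$ on $\D$. Set $G_\nu(z)=\int G(z,\cdot)\,d\nu$ on $\overline\D$, and $G_\nu(z)=G_\nu(z^*)$ outside. On $\D$ we have $dd^c\log|e_j|^2\geq-C_0\nu$ and $dd^c\log|e_j^\vee|^2\geq-C_0\nu$, where $C_0>0$ depends only on the Chern curvature of $\omega$. The maximum principle gives, on both sides of $\partial\D$,
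\begin{equation}\label{growth}
|e_j|^2\leq C_g\,e^{C_0G_\nu}.
\end{equation}

\medskip
{\em Step 3. A superharmonic majorant.}
Let $\D'=\{|z|<e^{5\delta}\}$, with Green function $G'$. Let $z,z'\in\D$ with $u(z)<3$. We have $G(z,z')\leq G'(z,z')$, and \eqref{green} shows that
$$
G(z,z')\leq C\,G'(z^*,z'^*)\ \text{ if }u(z')<4,\qquad
G(z,z')\leq C\,G'(z^*,z')\ \text{ if }u(z')\geq4 .
$$
Let $\nu^*$ be the reflection of $\nu|_{\{u<4\}}$. Then $U=C\int G'\,d(\nu+\nu^*)$ is a non-negative superharmonic function on $\D'$ such that
$$
U\geq4C_0G_\nu\qquad\text{on }\{|u|<3\}.
$$
For every $z'$ the mean of $G'(\cdot,z')$ on the circle $\{u=5\}$ is at most $20\delta$. By \eqref{size} the mean of $U$ on this circle is at most $C$. We replace $U$ on the disc $\{|z|<e^{-5\delta}\}$ by the harmonic function with the same boundary values. This preserves the properties above, and now $U(0)\leq C$.

\medskip
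{\em Step 4. The first multiplier.}
Choose a holomorphic function $h_0$ on $\{|z|<e^{-5\delta}\}$ with $|h_0|^2=e^{-U}$. Let $\chi=\chi(u)$ be a fixed cut-off function, equal to $0$ for $u\leq6$ and to $1$ for $u\geq7$. We apply H\"ormander's $L^2$-estimate on $\D'$ with the subharmonic weight
$$
-U+\log|z|^2+|z|^{2L}.
$$
The function $|z|^{2L}=e^{-4\pi u}$ is bounded on $\D'$. On the annulus $\{6\leq u\leq7\}$, whose area is at most $C/L$, its Laplacian is at least $cL^2$, and $|\partial_{\bar z}\chi|\leq CL$. So there is a function $y$ with
$$
\bar\partial y=h_0\,\bar\partial\chi,\qquad\int_{\D'}|y|^2e^U|z|^{-2}\,dA\leq C/L .
$$
In particular $y(0)=0$. The function $h_1=\chi h_0-y$ is holomorphic on $\D'$ and $|h_1(0)|^2=e^{-U(0)}\geq c$. Passing to the coordinate $w$ we obtain
\begin{equation}\label{Jk}
\sum_kJ_k\leq CL,\qquad\text{where }J_k=\int_{Q_k(3)}|h_1|^2e^U\,du\,d\theta .
\end{equation}
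By the mean value inequality $|h_1|^2\leq CJ_k$ on $Q_k(2)$. Hence $\oint|h_1|^2\leq C$.

Since $|e_j|^8\leq C_ge^U$ on $Q_k(2)$ by \eqref{growth}, we also get $\|h_1e_j\|_{L^8(Q_k(2))}\leq C_gJ_k^{1/2}$. The function $h_1e_j$ satisfies the inequality \eqref{dbar}. By H\"older's inequality the $L^{8/3}$-norm of $\bar\partial(h_1e_j)$ on $Q_k(2)$ is at most $C_gD_kJ_k^{1/2}$. The interior $L^p$-estimate for $\bar\partial$ and the Sobolev embedding give the same bound for $\sup_{Q_k(3/2)}|h_1e_j|$. Using \eqref{dbar} and the interior estimate once more, we obtain
\begin{equation}\label{W14}
\|h_1e_j\|_{W^{1,4}(Q_k(1))}\leq C_gD_k^2J_k^{1/2}\leq C_ge^{m_k},\qquad m_k:=2\log D_k+J_k .
\end{equation}

\medskip
{\em Step 5. The second multiplier, conclusion.}
By \eqref{size} and \eqref{Jk} we have $\sum m_k\leq CL$. Let $\zeta_k\in\partial\D'$ be the point $w=-5+ik$. The real part of $(\zeta_k+z)/(\zeta_k-z)$ is positive on $\D'$, and it is at least $c_0L$ on $Q_k(2)$ for an absolute constant $c_0>0$. Set
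$$
h_2=\exp\Big(-\frac1{c_0L}\sum_km_k\,\frac{\zeta_k+z}{\zeta_k-z}\Big),\qquad v_j=h_1h_2\,e_j .
$$
Then $|h_2|\leq1$ and $|h_2(0)|\geq c$. So (a) follows from \eqref{det}, and (b) follows from $\oint|h_1|^2\leq C$. The construction of $h_1$ and $h_2$ does not involve $g$, so $C_1$ is independent of $g$.

On $Q_k(2)$ we have $|h_2|\leq e^{-m_k}$. By Cauchy's inequality and \eqref{W14}, every test field satisfies $\|\xi\|_{W^{1,4}(Q_k(1))}\leq C_g$ for all $k$. In particular $|\xi|\leq C_g$ on $\{0\leq u\leq1\}$.

Let $(f_t)$ be a holomorphic family with derivative $\xi$. The vector $\partial_wf_t$ is holomorphic in $t$. For the Chern connection of $\omega$, its covariant derivative in $t$ is $\nabla_w\xi$ plus a torsion term. Thus at $t=0$
$$
\partial_t\partial_{\bar t}|\partial_wf_t|^4\leq C\big(|\partial_wf|^2|d\xi|^2+|\partial_wf|^4|\xi|^2\big).
$$
Since $P_L(f)\leq1$, the Cauchy--Schwarz inequality gives $\sL P_L(\xi)\leq C_g$. Finally Lemma \ref{lemleviI} and \eqref{size} give $\sL I(\xi)\leq C_gL$.
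\end{proof}

\section{Positivity of the adjoint class}\label{secpos}

We start by constructing a function on $\sA_x$ whose Levi form measures the size of a variation near the centre.

For every $x\in X$ choose a chart centred at $x$, with image the ball of radius $2$ in $\C^n$. We do this in such a way that $\omega$ is equivalent to the Euclidean metric, uniformly in $x$. For $f\in\sA_x$ let $\sum_{j\geq1}a_jz^j$ be its Taylor series in this chart, and set
$$
N(t)=2t+\sum_{j\geq1}j^2|a_j|^2t^j,\qquad\tau=\sup\{t\mid N(t)\leq1\}\in(0,\tfrac12].
$$
On $\{|z|\leq\sqrt\tau\}$ the series converges and has norm at most $\pi/\sqrt6<2$. So $f$ maps a slightly larger disc into the chart, and therefore $N(\tau)=1$. For $0<\varepsilon\leq1$ we set
$$
s(f)=\log\frac1\tau,\qquad V(f)=\sum_{j\geq1}|a_j|^2\tau^j,\qquad
\Psi_\varepsilon=s+\frac1{1+s}+\varepsilon V .
$$
By the implicit function theorem these functions depend smoothly on the restriction of $f$ to that larger disc, for the uniform norm. Hence they are smooth and weakly continuous on $\sA_x$. Note that $0\leq\Psi_\varepsilon\leq s+2$.

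For a tangent vector $\xi=\sum_{j\geq1}b_jz^j$ at $f$ we set $\|\xi\|_f^2=\sum|b_j|^2\tau^j$. This is the mean of its squared Euclidean norm on the circle $|z|=\sqrt\tau$.

\begin{lemma}\label{lemscale}
Let $f\in\sA_x$.
\begin{enumerate}
\item[\rm(a)] We have $T_\eta(f)\geq a\,s(f)-C$.
\item[\rm(b)] If $\varepsilon\leq(1+s(f))^{-3}$, then $\sL\Psi_\varepsilon(\xi)\geq\frac\varepsilon2\|\xi\|_f^2$ for every tangent vector $\xi$ to $\sA_x$ at $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\mu=f^*\eta$ and suppose that $\mu(D(0,\sqrt t))\leq a$ for some $t\leq1$. By Lemma \ref{lembrody} we have $|f'|\leq2R/\sqrt t$ on $D(0,\sqrt t/2)$. So $f$ maps $D(0,c\sqrt t)$ into the unit ball of the chart. Cauchy's inequalities give $N(c't)<1$ for a uniform constant $c'>0$, that is $t<\tau/c'$. Therefore
$$
T_\eta(f)=\int_0^1\mu(D(0,\sqrt t))\,\frac{dt}t\geq a\log\frac{c'}\tau .
$$

(b) Set $\sigma=\partial s(\xi)$. We have
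$$
\sL\big(|a_j|^2e^{-js}\big)(\xi)=\tau^j\big(|b_j-j\sigma a_j|^2-j|a_j|^2\,\sL s(\xi)\big).
$$
Applying this to the identity $2e^{-s}+\sum j^2|a_j|^2e^{-js}=1$, we see that $\sL s(\xi)\geq0$. Applying it to $V$ and using $\sum j^2|a_j|^2\tau^j\leq1$, we obtain
$$
\sL V(\xi)\geq\tfrac12\|\xi\|_f^2-|\sigma|^2-\sL s(\xi).
$$
Since $s(f)\geq\log2$, the first and second derivatives of $s\mapsto s+\frac1{1+s}$ at $s(f)$ are at least $\varepsilon$. The statement follows.
\end{proof}

\begin{proposition}\label{propnef}
There exists $\lambda\in(0,1)$ such that $T_\kappa+\lambda T_\eta\geq-C$ on $\sA$. In particular $K_X+\lambda\eta$ and $K_X+\eta$ are nef.
\end{proposition}

\begin{proof}
Set
$$
\lambda_0=\frac{n+1}a,\qquad\lambda=\frac{1+\lambda_0}2,\qquad B=\frac1{\lambda-\lambda_0},\qquad q=-T_\kappa-\lambda_0T_\eta .
$$
Let $f_0\in\sA_x$ be a disc with $T_\kappa(f_0)+\lambda T_\eta(f_0)\leq-1$, and set $M=q(f_0)$. Then
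$$
1\leq-T_\kappa(f_0)-\lambda T_\eta(f_0)\leq M,\qquad T_\eta(f_0)\leq BM .
$$
It is sufficient to prove that $M\leq C$.

\medskip
{\em Step 1. An extremal disc.}
Choose a smooth function $\chi:\R\to\R$ with $0\leq\chi'\leq1$ and $\chi\leq M+1$, such that $\chi(t)=t$ for $t\leq M$. On $\sA_x$ consider
$$
\Phi=\Psi_\varepsilon-T_\eta+2B\,\chi(q).
$$
We have $\Phi(f_0)\geq BM$. Since $a>2$, Lemma \ref{lemscale}(a) gives $\Phi\leq C-s+2B\chi(q)$. So $\Phi$ is bounded above, and every disc with $\Phi(f)\geq\sup\Phi-1$ satisfies
\begin{equation}\label{qlarge}
q(f)\geq M/2-C,\qquad1+s(f)\leq C_2M,
\end{equation}
with constants $C$ and $C_2\geq1$ independent of $\varepsilon$. We take $\varepsilon=(C_2M)^{-3}$ and apply Theorem \ref{thmmax} with $g=\omega$. Let $f$ and $v_1,\dots,v_n$ be the result.

\medskip
{\em Step 2. The second variation.}
Let $\xi$ be a test field with $\partial q(\xi)=0$. Then the second derivative of $\chi$ does not appear in $\sL\Phi(\xi)$. By \eqref{leviT} and Lemma \ref{lemscale}(b),
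$$
1\geq\sL\Phi(\xi)\geq\frac\varepsilon2\|\xi\|_f^2-C\oint|\xi|^2 .
$$
Hence $\|\xi\|_f^2\leq CM^3$.

After a unitary change of the $v_j$ we can suppose that $\partial q(zv_j)=0$ for $j<n$. This yields
$$
\log|v_j(0)|^2\leq s(f)+3\log M+C\qquad(j<n).
$$
There is also a test field $\xi=(c_nz+c_n'z^2)v_n$ with $|c_n|^2+|c_n'|^2=1$ and $\partial q(\xi)=0$. On the circle $|z|=\sqrt\tau$, the mean of $\log|c_nz+c_n'z^2|^2$ is
$$
\log\max(|c_n|^2\tau,|c_n'|^2\tau^2)\geq\log(\tau^2/2).
$$
For the Euclidean norm of the chart, $\log|v_n|^2$ is subharmonic, and the mean of $\log|\xi|^2$ on this circle is at most $\log\|\xi\|_f^2$. Thus
$$
\log|v_n(0)|^2\leq2s(f)+3\log M+C .
$$

\medskip
{\em Step 3. Conclusion.}
By Hadamard's inequality, Theorem \ref{thmmax}(a) and Lemma \ref{lemscale}(a),
$$
-T_\kappa(f)\leq(n+1)s(f)+3n\log M+C\leq\lambda_0T_\eta(f)+3n\log M+C .
$$
So $q(f)\leq3n\log M+C$, and \eqref{qlarge} shows that $M\leq C$.

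By Theorem \ref{thmenvelope} there is now a bounded $(\kappa+\lambda\eta)$-plurisubharmonic function. On a compact complex manifold, the class of a closed positive $(1,1)$-current with zero Lelong numbers is nef \cite{Dem92}. Thus $K_X+\lambda\eta$ is nef, and so is $K_X+\eta$.
\end{proof}

Set $\alpha=\kappa+\eta$ and let $0<t\leq1$. Since the class of $\alpha$ is nef, $\alpha+t\omega+dd^c\psi$ is a Hermitian metric for some smooth function $\psi$. By Cherrier's theorem \cite{Che87} there is a smooth function $\varphi_t$ such that
\begin{equation}\label{MA}
g_t:=\alpha+t\omega+dd^c\varphi_t>0,\qquad g_t^n=e^{\varphi_t}\omega^n .
\end{equation}

\begin{proposition}\label{propvolume}
We have $|\varphi_t|\leq C$ for all $t\in(0,1]$.
\end{proposition}

\begin{proof}
At a maximum point of $\varphi_t$ we have $g_t\leq\alpha+t\omega\leq C\omega$, which gives the upper bound.

Let $x$ be a minimum point of $\varphi_t$, and set $\rho=\alpha+dd^c\varphi_t$. This form is closed, and by \eqref{MA}
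$$
\rho=\kappa_{g_t}+\eta,\qquad\rho\leq g_t .
$$
For $f\in\sA_x$, formula \eqref{riesz}, Proposition \ref{propnef} and Lemma \ref{lemscale}(a) give
$$
T_\rho(f)=T_\alpha(f)+\oint\varphi_t\circ f-\varphi_t(x)\geq T_\alpha(f)\geq2(1-\lambda)s(f)-C .
$$
Thus the function $\Phi=\Psi_\varepsilon-(1-\lambda)^{-1}T_\rho$ on $\sA_x$ satisfies $\Phi\leq C-s$. It is non-negative at the constant disc. So every disc with $\Phi(f)\geq\sup\Phi-1$ satisfies
$$
1+s(f)\leq C_3,\qquad T_\rho(f)\leq C,
$$
with constants independent of $t$ and $\varepsilon$.

We take $\varepsilon=C_3^{-3}$ and apply Theorem \ref{thmmax} with $g=g_t$. For $\xi=zv_j$, Lemma \ref{lemscale}(b) and \eqref{leviT} give
$$
\frac\varepsilon2\|\xi\|_f^2\leq1+\frac1{1-\lambda}\oint\rho(\xi)\leq1+\frac1{1-\lambda}\oint|\xi|_{g_t}^2\leq C .
$$
Since $s(f)$ is bounded, it follows that $|v_j(0)|\leq C$. By \eqref{MA} and Theorem \ref{thmmax}(a),
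$$
\varphi_t(x)+C\geq\log|v_1(0)\wedge\dots\wedge v_n(0)|^2_{g_t}\geq-T_{\kappa_{g_t}}(f)-C_1\geq-T_\rho(f)-C_1 .
$$
Hence $\varphi_t(x)\geq-C$.
\end{proof}

\section{Proof of the main theorem}

We will need the following special case of a criterion of Hacon and Xie.

\begin{theorem}[{\cite[Thm.1.7]{HX26}}]\label{thmHX}
Let $X$ be a compact manifold in the class $\mathcal C$, and let $\beta$ be a nef class such that $K_X+\beta$ is nef and big. If $K_X+\beta$ has positive degree on every rational curve, then it is a K\"ahler class.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmmain}]
{\em Step 1. Proof of {\rm(a)}.}
The class of $\alpha=\kappa+\eta$ is nef by Proposition \ref{propnef}. On a coordinate ball we have $0<g_t\leq dd^c(\varphi_t+C|z|^2)$, and these plurisubharmonic potentials are uniformly bounded by Proposition \ref{propvolume}. The Chern--Levine--Nirenberg inequality thus gives
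\begin{equation}\label{CLN}
\int_Xg_t^k\wedge\omega^{n-k}\leq C\qquad(0\leq k\leq n).
\end{equation}
Moreover $\int_Xg_t^n\geq c$ by \eqref{MA} and Proposition \ref{propvolume}. By Stokes' theorem
$$
\int_X\alpha^n=\int_X(g_t-t\omega)^n\geq c-Ct,
$$
which is positive for small $t$.

\medskip
{\em Step 2. If the class of $\eta$ is rational, then $X$ is Moishezon.}
A closed real $(1,1)$-form with integral class is the curvature form of a Hermitian holomorphic line bundle. So there are an integer $m>0$ and a line bundle $F$ that carries, for every $t$, a metric with curvature $m\rho_t$, where $\rho_t=g_t-t\omega$.

Let $X_t$ be the set where $\rho_t$ is non-degenerate and has at most one negative eigenvalue. Diagonalising $\omega$ with respect to $g_t$ gives the pointwise inequality
$$
\mathbf 1_{X_t}\,\rho_t^n\geq g_t^n-nt\,g_t^{n-1}\wedge\omega
$$
(cf. \cite{Tra95}). By \eqref{CLN} we obtain $\int_{X_t}\rho_t^n>0$ for small $t$. Demailly's holomorphic Morse inequalities \cite{Dem85}, which hold on every compact complex manifold, state that
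$$
h^0(X,F^{\otimes k})\geq\frac{(km)^n}{n!}\int_{X_t}\rho_t^n-o(k^n).
$$
So $F$ is big and $X$ is Moishezon. In particular $X$ is in the class $\mathcal C$.

\medskip
{\em Step 3. Proof of {\rm(b)}.}
By Step 2 we can suppose that $X$ is in the class $\mathcal C$. A nef class of positive volume on a compact K\"ahler manifold is big \cite[Thm.0.5]{DP04}. Applying this on a K\"ahler modification of $X$, we see that $K_X+\eta$ is big.

Let $\Gamma\subset X$ be a rational curve. By \eqref{H} we have $\eta\cdot\Gamma>0$. Since $K_X+\lambda\eta$ is nef,
$$
(K_X+\eta)\cdot\Gamma\geq(1-\lambda)\,\eta\cdot\Gamma>0 .
$$
Thus $K_X+\eta$ is K\"ahler by Theorem \ref{thmHX}. If this class is rational, $X$ is projective by Kodaira's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corkaehler}]
Choose a K\"ahler class $\omega_0$ such that $\alpha_0=K_X+\omega_0$ lies on the boundary of the K\"ahler cone, and fix $\frac{n+1}{n+2}<b<1$. For $k\geq1$ let $\eta_k$ be a K\"ahler form in the class $b\omega_0+k\alpha_0$. The class
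$$
K_X+\eta_k=(k+1)\alpha_0-(1-b)\omega_0
$$
is not nef. By Theorem \ref{thmmain}(a) there is an entire curve of $\eta_k$-area at most $n+1$. Having finite area, it extends to $\PP^1$ \cite{Gro85}. Its image $\Gamma_k$ satisfies
$$
b\,\omega_0\cdot\Gamma_k+k\,\alpha_0\cdot\Gamma_k\leq n+1 .
$$
Curves of bounded area represent only finitely many classes in $H_2(X,\R)$. Hence $\alpha_0\cdot\Gamma_k=0$ for large $k$, and the integer $-K_X\cdot\Gamma_k=\omega_0\cdot\Gamma_k$ is positive and at most $(n+1)/b<n+2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corkobayashi}]
Apply Theorem \ref{thmmain}(b) with $\eta=0$.
\end{proof}

\begin{remark}
For Corollary \ref{corkobayashi} one can do without Theorem \ref{thmHX}. By Step 2, where we may take $F=K_X$, the manifold $X$ is bimeromorphic to a projective manifold of general type. So it has a canonical model $X'$ \cite{BCHM10}. The fibres of a resolution of $X'$ are rationally chain connected \cite{HM07} and $X$ has no rational curves, so $X'\dashrightarrow X$ is a morphism. The divisor $K_{X'/X}$ is effective, exceptional and relatively ample. By the negativity lemma it is zero, so the morphism is an isomorphism.
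\end{remark}

\begin{proof}[Proof of Corollary \ref{corfibration}]
Suppose that no fibre contains an entire curve. By Corollary \ref{corkobayashi} the bundle $K_X$ is ample on a general fibre of $X\to\pi(X)$. For large $m$ the map $X\dashrightarrow\PP(\pi_*K_X^{\otimes m})$ is therefore bimeromorphic onto its image, and $X$ is in the class $\mathcal C$.

Let $\omega_Y$ be a K\"ahler form on $Y$. If $f$ is an entire curve in $X$, then $\pi\circ f$ is not constant. So it has infinite area or extends to $\PP^1$. The areas of rational curves in $Y$ are bounded below by a positive constant. Hence $\eta=k\,\pi^*\omega_Y$ satisfies \eqref{H} for large $k$, and $X$ is K\"ahler by Theorem \ref{thmmain}(b). The last statement follows from Corollary \ref{corkaehler}.
\end{proof}

\end{document}
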